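\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bx}{\mathbf x}
\newcommand{\CH}{\mathcal H}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CT}{\mathcal T}
\newcommand{\CD}{\mathcal D}
\newcommand{\SG}{\mathsf\Gamma}
\newcommand{\SP}{\mathsf P}
\newcommand{\sn}{\mathsf n}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Completeness of natural orbitals]{Completeness of natural orbitals for atoms with at least four electrons}
\author{Claude}
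\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\psi$ be an exponentially decaying eigenfunction of the Schr\"odinger operator of an atom with $N$ electrons and nuclear charge $Z>1$, and let $\SG$ be its one-particle density operator. We prove that $\ker\SG=\{0\}$ whenever $N\ge4$. Thus no occupation number vanishes, and the occupied natural orbitals form a basis of $L^2(\R^3)$. No assumption is made on the symmetry or the energy of $\psi$, or on its behaviour at coalescence points. For $N=2$ and $N=3$ the statement is false.

The proof takes place at infinity. We find a ray along which one electron stays bound while the others recede. A vector in $\ker\SG$ imposes an additional differential equation on the receding electrons. The monodromy of their Coulomb phases shows that this equation has no solutions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

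\subsection{Background}
An atom with $N$ electrons and a nucleus of charge $Z>0$ is described by the operator
\[
\CH=\CH_N=-\Delta+V,\qquad V(\bx)=-\sum_{j=1}^N\frac{Z}{|x_j|}+\sum_{j<k}\frac1{|x_j-x_k|},
\]
self-adjoint on $W^{2,2}(\R^{3N})\subset L^2(\R^{3N})$. Let $\psi\ne0$ satisfy
\begin{equation}\label{eq:eigen}
\CH\psi=E\psi,\qquad e^{c|\bx|}\psi\in L^2(\R^{3N})\quad\text{for some }c>0.
\end{equation}
The decay is automatic unless $E$ is a threshold \cite{CT,FH}. It also holds for discrete eigenvalues in a symmetry sector, and in particular for fermionic bound states below the ionization threshold. Write $\bx=(\hat\bx_j,x_j)$. The \emph{one-particle density operator} $\SG$ has the kernel
\[
\gamma(x,y)=\sum_{j=1}^N\int_{\R^{3N-3}}\overline{\psi(\hat\bx_j,x)}\,\psi(\hat\bx_j,y)\,d\hat\bx_j .
\]
Its eigenfunctions are the \emph{natural orbitals} and its eigenvalues are the \emph{occupation numbers} \cite{Low}.

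Friesecke \cite{Fr} proved that $\SG$ has infinite rank for ground states. Sobolev \cite{Sob} showed that $k^{8/3}\lambda_k(\SG)$ has a limit. Fournais and Sobolev \cite{FS} expressed this limit through $\psi$ and found the exponent $10/3$ for totally antisymmetric $\psi$. These results concern the positive eigenvalues, and leave open an older question: \emph{can an occupation number be equal to zero?}

This question arises in the extended Koopmans theorem \cite{MPL,KD} and in density matrix functional theory \cite{Gil}. For example, a non-local potential supported on $\ker\SG$ can be added to $\CH$ without affecting $\psi$. Conflicting answers have been proposed, see \cite{MZP,CP,GvL}. Giesbertz and van Leeuwen \cite{GvL} proved non-vanishing for certain two-particle wave functions of product form, among them that of the harmonically confined pair. We know of no such result for the exact eigenfunctions of an atom.

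\subsection{Main results}

\begin{thm}\label{thm:main}
Let $N\ge4$ and $Z>1$, and let $\psi\neq0$ satisfy \eqref{eq:eigen}. Then $\ker\SG=\{0\}$. Equivalently, if $f\in L^2(\R^3)$ and
\begin{equation}\label{eq:kernel}
\int_{\R^3}\psi(\hat\bx_j,x)f(x)\,dx=0\quad\text{a.e.},\qquad j=1,\dots,N,
\end{equation}
then $f=0$.
\end{thm}

\begin{cor}\label{cor:spin}
Let $N\ge4$, $Z>1$, and let $\Psi$ be an exponentially decaying eigenfunction for $N$ fermions of spin $1/2$. Then its spin-summed density operator is injective. If $\Psi$ has total spin $\mathsf s$ and spin projection $\mathsf m$, with $\mathsf s=0$ or $|\mathsf m|<\mathsf s$, then its density operator on $L^2(\R^3;\C^2)$ is injective as well.
\end{cor}

\begin{proof}
The spin-summed operator $\SG$ is the sum of the density operators of the spin components of $\Psi$. For $\mathsf s=0$ both spin blocks equal $\SG/2$. Otherwise, by the Wigner--Eckart theorem, they equal $(\SG\pm \mathsf m\mathsf s^{-1}Q)/2$, with $\SG$ and $Q$ independent of $\mathsf m$. Taking $\mathsf m=\mathsf s$ shows that $\pm Q\le\SG$, and the claim follows.
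\end{proof}

The restriction on $N$ is sharp.

\begin{prop}\label{prop:counter}
For $N=2,3$ and all large $Z$ there is a totally antisymmetric $\psi\ne0$ satisfying \eqref{eq:eigen} such that $\ker\SG$ contains all radial functions.
\end{prop}

\begin{proof}
Consider antisymmetric functions with $\psi(Ox_1,\dots,Ox_N)=(\det O)\psi(\bx)$. Here $O$ runs over $O(3)$ if $N=3$, and over the stabilizer of an axis if $N=2$. For radial $f$ the integrals \eqref{eq:kernel} obey the same transformation law. Any $N-1$ vectors are fixed by a reflection in the group, so these integrals vanish.

In particular no electron occupies an $s$-orbital. Without the repulsion, the spectrum in this sector therefore begins with the isolated eigenvalue $-NZ^2/16$ of the configuration $2p^N$. For large $Z$ it persists as a discrete eigenvalue, and the eigenfunction decays exponentially by the Combes--Thomas argument.
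\end{proof}

\begin{remark}
Theorem \ref{thm:main} covers the ground states and the bound excited states of all neutral atoms from beryllium on. We do not settle the ground states of two- and three-electron atoms, or the individual spin blocks when $|\mathsf m|=\mathsf s>0$. Molecules are not covered, since the proof uses the homogeneity of $V$.
\end{remark}

\subsection{Outline of the proof}
The asymptotics in \cite{FS} come from the coalescence points, where $\psi$ might vanish to a high order. We work at infinity instead.

\emph{Step 1: a ray with one bound electron.} Heuristically, electrons leave an atom one group after another, and each time the ion is left in an eigenstate \cite{KD}. We prove a version of this picture that continues until one electron remains (Theorem \ref{thm:channel}). The weighted estimates build on Froese--Herbst \cite{FH} and Yafaev \cite{Ya}. For lower bounds on spherical averages see \cite{FHOS,Goto}.

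\emph{Step 2: an overdetermined system.} Along this ray the bound electron follows the others adiabatically, as in \cite{NS}. Thus $\psi$ is described to all orders by a function $\chi$ of the outer electrons with finitely many components. It solves an effective Schr\"odinger equation $P\chi\approx0$, and \eqref{eq:kernel} adds an equation $B\chi\approx0$.

\emph{Step 3: monodromy.} The complex characteristic variety of this system is a union of free trajectories. Continuation around the branch points of the Coulomb potential forces it to be invariant under further Hamiltonian flows. The use of periods along complex trajectories is in the spirit of Ziglin \cite{Zig}.

\emph{Step 4: three null vectors.} These flows bring three outer electrons to linearly independent complex null vectors $\sn_1,\sn_2,\sn_3$. There the equation $B\chi\approx0$ yields
\[
\int f(x)\phi(x)\prod_{j=1}^3(\sn_j\cdot x)^{\alpha_j}\,dx=0\quad\text{for all }\alpha_1,\alpha_2,\alpha_3,
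\]
with a hydrogenic eigenfunction $\phi\neq0$. Hence $f=0$. Three outer electrons are needed, which explains the condition $N\ge4$.

\subsection{Plan of the paper}
Section \ref{sect:prelim} lists the facts we quote. Step 1 occupies Sections \ref{sect:decay}--\ref{sect:max}. Steps 2, 3 and 4 are carried out in Sections \ref{sect:red}, \ref{sect:char} and \ref{sect:proof} respectively.

\subsection{Notational conventions}
We put $d=3N$, denote points of $\R^d$ by $z$, and set $x_0=0$. The relation $A\lesssim B$ means $A\le CB$ with $C$ independent of the asymptotic parameters. For complex vectors the products $u\cdot v$ and $u^2=u\cdot u$ are bilinear, and $u$ is \emph{null} if $u^2=0$.

\section{Many-body operators}\label{sect:prelim}

A \emph{collision subspace} is $\R^d$ or an intersection of subspaces $\{x_j=x_k\}$, $0\le j<k\le N$. Let $Y(z^0)$ be the smallest one containing $z^0$. Near $z^0$ we write $Y=Y(z^0)$, $X=Y^\perp$, $z=(y,x)$, $z^0=(y^0,0)$, and
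\[
V=V^X(x)+V^Y(y,x),
\]
where $V^X$ collects the terms singular at $z^0$. Put $H^X=-\Delta_x+V^X$, with $H^X=0$ on $\C$ if $X=\{0\}$. Let $\CT$ be the set of eigenvalues of all $H^X$ with $Y\ne\{0\}$.

\begin{prop}\label{prop:facts}
\begin{enumerate}
\item[(a)] The set $\CT\subset(-\infty,0]$ is closed and has no accumulation points from above \cite{FH,Per}.
\item[(b)] Let $X\neq\{0\}$ and $H^X\phi=\tau\phi$, $\phi\neq0$. Then $\tau<0$. If $e^{\beta|x|}\phi\in L^2$ with $\beta>0$, then $\tau+\beta^2\le0$ \cite{FH,FHHH}.
\item[(c)] For $0<\theta<\pi/2$ the spectrum of $-e^{-2i\theta}\Delta+e^{-i\theta}V$ lies in the closed lower half-plane \cite{BC}, \cite[\S XIII.10]{RS}.
\item[(d)] For every $\delta>0$ there is a convex function $m$ on $X$, homogeneous of degree one and smooth off the origin, with $|x|\le m(x)\le(1+\delta)|x|$ and the following property. Near each non-zero point of a collision subspace of $X$, it depends only on the projection of $x$ to that subspace \cite{Ya,HS}.
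\end{enumerate}
\end{prop}

By the virial theorem, a cluster of two or more electrons without the nucleus has no eigenvalues. Hence $H^X$ has none if it contains such a cluster.

Let $F$ be real and smooth on the support of $u$, with $\nabla F\cdot\nabla V$ bounded there, and let $v=e^Fu$. Splitting $e^F(\CH-E)e^{-F}$ into its symmetric and antisymmetric parts gives the Carleman inequality
\begin{multline}\label{eq:carl}
\|e^F(\CH-E)u\|^2\ge\|(\CH-E-|\nabla F|^2)v\|^2+4\int F''(\nabla v,\nabla\bar v)\\
+\int\big(4F''(\nabla F,\nabla F)-\Delta^2F-2\nabla F\cdot\nabla V\big)|v|^2 .
\end{multline}

Finally, let $g$ be a Hilbert space valued holomorphic function of exponential type in a sector contained in $\{\re\lambda>0\}$. Its indicator is $\mathsf i(\theta)=\limsup_{r\to\infty}r^{-1}\log\|g(re^{i\theta})\|$. By the Phragm\'en--Lindel\"of principle, $\mathsf i(\theta)/\cos\theta$ is a convex function of $\tan\theta$ (or is identically $-\infty$), and the corresponding upper bounds for $g$ are locally uniform in $\theta$ \cite[Ch.~I]{Lev}.

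\section{The decay function}\label{sect:decay}

In Sections \ref{sect:decay}--\ref{sect:max}, $\psi$ is any non-zero solution of \eqref{eq:eigen}, with arbitrary $N$.

\subsection{Complex dilations}
For $\lambda>0$ the function $\psi_\lambda(z)=\psi(\lambda z)$ solves
\begin{equation}\label{eq:dil}
(-\Delta+\lambda V-\lambda^2E)\psi_\lambda=0 .
\end{equation}
The next statement is classical when $E$ is not a threshold. We need it at thresholds too.

\begin{prop}\label{prop:dil}
The map $\lambda\mapsto\psi_\lambda\in W^{2,2}(\R^d)$ extends holomorphically to $\re\lambda>0$.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $u$ solve \eqref{eq:dil} with $|\lambda|=1$, and let $e^{\beta|z|}u\in L^2$. The Taylor coefficients $u_n$ of $s\mapsto u(s\,\cdot)$ at $s=1$ satisfy $(n+1)u_{n+1}=(z\cdot\nabla-n)u_n$ and
\[
-\Delta u_n+\lambda V(u_n+u_{n-1})-\lambda^2E(u_n+2u_{n-1}+u_{n-2})=0 .
\]
Write $\|\cdot\|_b=\|e^{b|z|}\cdot\|$. By Hardy's inequality, $\|\nabla u_n\|_b\lesssim\sum_{j\le2}\|u_{n-j}\|_b$ for $0\le b\le\beta$. Hence
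\[
\|u_{n+1}\|_{b-\delta}\lesssim\Big(1+\frac1{(n+1)\delta}\Big)\sum_{j\le2}\|u_{n-j}\|_b .
\]
Iterating with $\delta=\beta/2M$ gives $\|u_M\|_{\beta/2}\le C_\beta^M\|u\|_\beta$. So the dilations of $u$ extend, with exponential decay, to a disc whose radius depends only on $\beta$.

\emph{Step 2.} Suppose that $\psi_\lambda$ extends to $|\arg\lambda|<\theta_0<\pi/2$, with locally uniform exponential decay. The restriction $g(\lambda)$ of $\lambda^{(d-1)/2}\psi_\lambda$ to the unit sphere satisfies
\[
g''=(\lambda^{-2}\Lambda+\lambda^{-1}V-E)g,\qquad \Lambda=-\Delta_{\mathbb S}+(d-1)(d-3)/4 .
\]
We claim that its indicator obeys $\mathsf i(\theta)\le\mathsf i(0)\cos\theta$. Since $\mathsf i(0)<0$, Step 1 then extends $\psi_\lambda$ beyond $\theta_0$, which proves the proposition.

By complex conjugation it suffices to consider $\theta>0$. If the claim fails, then by convexity there are $\theta_1\in(0,\theta_0)$ and $\sigma$ with $\re\sigma>0$, $\im\sigma>0$ such that
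\[
\mathsf i(\theta)=-\re(\sigma e^{i\theta})+o(\theta-\theta_1).
\]
Put $v=e^{\sigma\lambda}g$ and fix $\eps>0$. For small $\delta$ there are arbitrarily large $r$ such that $\log\|v\|\le\eps\delta r/2$ on the disc $|\lambda-re^{i\theta_1}|\le\delta r$, and $\log\|v\|\ge-\eps\delta r/4$ at its centre. The maximum of $\|v(\lambda)\|e^{-\eps|\lambda-re^{i\theta_1}|}$ is then attained at a point $\lambda_*$ within $3\delta r/4$ of the centre. Cauchy's estimates on a disc of radius $1/\eps$ give $\|v'\|+\|v''\|\lesssim\eps\|v\|$ at $\lambda_*$. Therefore
\[
\|(\lambda_*^{-2}\Lambda+\lambda_*^{-1}V-E-\sigma^2)g(\lambda_*)\|\lesssim\eps\|g(\lambda_*)\| .
\]
By Hardy's inequality on the sphere, each term on the left is $O(\|g(\lambda_*)\|)$. Multiply $g(\lambda_*)(z/|z|)$ by $|z|^{-(d-1)/2}$ and by a radial cut-off of width $\sqrt r$ around $|z|=|\lambda_*|$. As $\eps,\delta\to0$ we obtain a Weyl sequence for $-e^{-2i\theta_1}\Delta+e^{-i\theta_1}V$ at the point $E+\sigma^2$. Since $\im\sigma^2>0$, this contradicts Proposition \ref{prop:facts}(c).
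\end{proof}

Define the \emph{decay function}
\[
S(z)=\sup\{a:\ \|\psi_R\|_{L^2(U)}=O(e^{-aR}),\ R\to\infty,\ \text{for some neighbourhood $U$ of }z\}.
\]
It is lower semicontinuous and homogeneous of degree one, and $S(z)\ge c|z|$. The indicator of the restriction of $\psi_\lambda$ to a compact set $K$ is non-positive for all $|\theta|<\pi/2$. A convex function on $\R$ that is bounded above is constant. Hence, if $S>a$ on $K$,
\begin{equation}\label{eq:PL}
\|\psi_\lambda\|_{L^2(K)}\lesssim e^{-a\re\lambda},\qquad |\arg\lambda|\le\pi/4,\quad|\lambda|\ge1 .
\end{equation}

\subsection{Tangencies}
\begin{dfn}
A \emph{tangency} consists of a point $z^0=(y^0,0)$ and a real polynomial $\varphi(y)$ such that $S(z^0)=\varphi(y^0)$ and, for some $c,\beta>0$,
\begin{equation}\label{eq:tang}
S(y,x)\ge\varphi(y)+c|y-y^0|^2+\beta|x|
\end{equation}
near $z^0$. Its \emph{momentum} is $\xi=\nabla\varphi(y^0)$ and its \emph{energy} is $\tau=E+|\xi|^2$.
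\end{dfn}

Let $z^0\neq0$ be a tangency, and let $\vartheta$ be a cut-off with small support, equal to $1$ near $z^0$. Put
\[
v_R(z)=\vartheta(z/R)\,e^{R\varphi(y/R)}\psi(z).
\]
We let $R\to\infty$ along a sequence on which $\|v_R\|\ge e^{-o(R)}$. Such a sequence exists because $S(z^0)=\varphi(y^0)$. Quantities that are $O(e^{-cR})$ are called \emph{negligible}. By \eqref{eq:tang} and interior elliptic estimates, $v_R$, its gradient and all its $y$-derivatives are negligible where $z/R$ lies outside a fixed neighbourhood of $z^0$. In particular, a change of $\vartheta$ is negligible.

The next lemma says that $v_R$ does not oscillate in $y$. Its proof imitates the local form of Bochner's tube theorem, cf.\ \cite[\S9.6]{Hor}.

\begin{lem}\label{lem:real}
For every $\eps>0$, the Fourier transforms in $y$ of $v_R$ and of its $y$-derivatives are negligible in $L^2(\{|p|\ge\eps\})$.
\end{lem}

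\begin{proof}
Let $|\arg\lambda|\le\pi/4$ and $|\lambda|\ge1$. For $k\le M$ let $a_k$ be the largest $L^2$-norm of a $y$-derivative of $\psi_\lambda$ of order $k$, over the ball of radius $b(2-k/M)$ around $z^0$. Here $b$ is small. Differentiate \eqref{eq:dil}, and use the analyticity of $V^Y$ and the inequalities of Caccioppoli and Hardy:
\[
a_{k+1}\le C(M+|\lambda|)a_k+C\sum_{l\ge1}(CM)^la_{k-l}.
\]
Hence $a_M\le(C'(M+|\lambda|))^M$. So for a small neighbourhood $U$ of $z^0$ the function
\[
G(\lambda,w)=(e^{\lambda\varphi}\psi_\lambda)(\,\cdot+w)\in L^2(U)
\]
is holomorphic for $w\in Y\otimes\C$, $|w|<2b_1$, and $\log\|G\|\le C|\lambda|$. For real $w$ we have $\log\|G\|\le o(|\lambda|)$ by \eqref{eq:PL}.

Let $w_1,w_2$ be real and of length at most $r\ll b_1$. Consider $G(\lambda,w_1+iw_2(R/\lambda)^2)$ on the part of the sector where $|\lambda|\ge R\sqrt{r/b_1}$. On the two rays the second argument is real. On the arc $\log\|G\|\lesssim R\sqrt r$, and the harmonic measure of the arc at $\lambda=R$ is $O(r)$. Therefore
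\[
\log\|G(R,w_1+iw_2)\|\le CRr^{3/2}+o(R).
\]
Take cut-offs $\vartheta_M$ with $|\p^\alpha\vartheta_M|\le(CM)^{|\alpha|}$ for $|\alpha|\le M$, see \cite[\S1.4]{Hor}. By Cauchy's estimates, the $y$-derivatives of order $M$ of $\vartheta_MG(R,0)$ are bounded by $(CM/r)^Me^{CRr^{3/2}+o(R)}$. Choose $M\sim c\eps rR$ with $c$ small. Then the Fourier transform at frequencies above $\eps R$ is bounded by $e^{-M+CRr^{3/2}+o(R)}$, which is negligible for small $r$. A fixed number of additional derivatives costs only a power of $R$.
\end{proof}

\begin{lem}\label{lem:eigen}
The energy $\tau$ of a tangency $z^0\ne0$ is an eigenvalue of $H^X$. Let $\alpha$ be the supremum of the slopes $\beta$ for which \eqref{eq:tang} holds with some $c$ and some neighbourhood. Then there is an eigenfunction $\phi$ with $e^{\beta|x|}\phi\in L^2$ for all $\beta<\alpha$.
\end{lem}

\begin{proof}
The equation for $\psi$ gives $\|\nabla v_R\|\lesssim\|v_R\|$. Together with Lemma \ref{lem:real} it also gives
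\begin{equation}\label{eq:quasi}
\|(H^X-\tau)v_R\|=o(\|v_R\|).
\end{equation}
This settles the case $X=\{0\}$. Otherwise let $0<\beta<\beta_1<\alpha$, and take $m$ from Proposition \ref{prop:facts}(d) with $(1+\delta)\beta_1<\alpha$. Apply \eqref{eq:carl} with
\[
F=R\varphi(y/R)+\mathsf k(m(x)),\qquad \mathsf k(t)=\beta_1t-M\log t+Mt^2/2R,
\]
and $u=\vartheta(z/R)\zeta(x)\psi$. Here $\zeta=0$ for $|x|\le T$ and $\zeta=1$ for $|x|\ge2T$. We choose first $M$ large, then $T$ large and the support of $\vartheta$ small, so that $\mathsf k'$ is close to $\beta_1$ on the support of $u$.

The properties of $m$ give
\[
\nabla F\cdot\nabla V=O(|x|^{-2}),\qquad \Delta^2F=O(|x|^{-2}),\qquad F''\ge \mathsf k''\,\nabla m\otimes\nabla m-C/R,
\]
with constants independent of $M$. Moreover, $\|\nabla v\|\lesssim\|v\|+\|(\CH-E-|\nabla F|^2)v\|$. Since $\mathsf k''=M(t^{-2}+R^{-1})$, for large $M$ and $R$ we obtain
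\[
\||x|^{-1}e^Fu\|\lesssim\|e^F(\CH-E)u\|.
\]
On the right, the commutator with $\vartheta$ is negligible by \eqref{eq:tang}, and the commutator with $\zeta$ is $O(\|v_R\|)$. Thus $\|e^{\beta|x|}v_R\|\lesssim\|v_R\|$.

Consider the partial traces over $y$ of the projections onto $v_R$. They have bounded kinetic energy and bounded exponential moments, so a subsequence converges in trace norm. The limit $\varrho$ does not depend on $\vartheta$. It satisfies $(H^X-\tau)\varrho=0$ by \eqref{eq:quasi}, and $\operatorname{tr}(e^{2\beta|x|}\varrho)<\infty$ for all $\beta<\alpha$. Take for $\phi$ an eigenvector of $\varrho$ with non-zero eigenvalue.
\end{proof}

\section{Channels}\label{sect:chan}

\subsection{Subgradients}
We call $\zeta$ a \emph{subgradient} of $S$ at $z^0$ if $S(z^0)<\infty$ and
\[
S(z)\ge S(z^0)+\zeta\cdot(z-z^0)-C|z-z^0|^2
\]
near $z^0$. The same term is used for other functions.

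Suppose that $\varphi(y^0)=S(z^0)$ and $S-\varphi\ge c|y-y^0|^2-C|x|$ near $z^0$. With a small $b>0$ put
\begin{equation}\label{eq:mu}
\mu(x)=\min_{|y-y^0|\le b}\big(S(y,x)-\varphi(y)\big).
\end{equation}
This function has two elementary properties.
\begin{enumerate}
\item[(M1)] Let $x_n\to0$, $\mu(x_n)\to0$, and let $\eta_n$ be a subgradient of $\mu$ at $x_n$. Then the minimizers $y_n$ tend to $y^0$, and $(\nabla\varphi(y_n),\eta_n)$ is a subgradient of $S$ at $(y_n,x_n)$.
\item[(M2)] If $0<\beta<\liminf_{x\to0}\mu(x)/|x|$, then \eqref{eq:tang} holds near $z^0$. To see this, take a convex combination of the two lower bounds for $S-\varphi$.
\end{enumerate}

\begin{lem}\label{lem:sandwich}
Let $\zeta$ be a subgradient of $S$ at $z^0\ne0$, and let $\xi$ be its projection to $Y(z^0)$. Then $|\xi|^2\le t-E\le|\zeta|^2$ for some $t\in\CT$.
\end{lem}

\begin{proof}
We use induction on $\dim X$. Take $\varphi=S(z^0)+\xi\cdot(y-y^0)-C|y-y^0|^2$ with large $C$. The set
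\[
K=\{\eta\in X:\ \mu(x)\ge\eta\cdot x-o(|x|)\ \text{as }x\to0\}
\]
is closed and convex, and contains $\zeta-\xi$. If $X=\{0\}$, or if $0$ is an interior point of $K$, then $z^0$ is a tangency and Lemma \ref{lem:eigen} applies.

Otherwise the point $\eta\in K$ nearest to $0$ lies on $\p K$. Pick $\eta'\notin K$ with $|\eta'-\eta|<\eps$. There are $c>0$ and $0\neq x_n\to0$ with $\mu(x_n)\le\eta'\cdot x_n-c|x_n|$. Minimize
\[
\mu(x)-\eta'\cdot x+c|x|^2/(2|x_n|)
\]
over a ball on which $\mu(x)\ge\eta\cdot x-\eps|x|$. The minimum is negative, so a minimizer satisfies $0<c|x|/|x_n|<4\eps$. By (M1), $S$ has subgradients arbitrarily close to $(\xi,\eta)$ at points whose collision subspaces strictly contain $Y$. Apply the induction hypothesis, and recall that $\CT$ is closed and $|\eta|\le|\zeta-\xi|$.
\end{proof}

\subsection{Passing to a smaller core}
A \emph{channel with core $k$} is a tangency with two further properties. At $z^0$, exactly $k$ electrons sit at the nucleus and the others are pairwise distinct. Also, \eqref{eq:tang} holds for $y$ near $y^0$ and \emph{all} $x$. Thus $X=\R^{3k}$ and $H^X=\CH_k$. The origin is a channel with core $N$ and energy $E$.

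For a channel with core $k\ge1$ define $\mu$ by \eqref{eq:mu}, and put
\[
\mu_0(x)=\liminf_{t\downarrow0,\,x'\to x}\frac{\mu(tx')}t,\qquad
\alpha=\min_{|e|=1}\mu_0(e)>0,\qquad \mathcal E=\{|e|=1:\mu_0(e)=\alpha\}.
\]
At the origin $\mu_0=S$. By (M2) and Lemma \ref{lem:eigen}, or by the definition of $S$ in the case of the origin,
\begin{equation}\label{eq:core}
\CH_k\phi=\tau\phi\ \text{ for some }\phi\ne0\text{ with }e^{\beta|x|}\phi\in L^2\text{ for all }\beta<\alpha .
\end{equation}
In particular $\tau+\alpha^2\le0$.

\begin{lem}\label{lem:emit}
Choose $e_0\in\mathcal E$ whose collision subspace $Y_1\subset X$ has the largest possible dimension. Write $x=(y',x')$, with $y'\in Y_1$ and $x'\perp Y_1$.
\begin{enumerate}
\item[(a)] The set $\mathcal E$ contains all unit vectors $e\in Y_1$ near $e_0$. For each of them, $\mu_0(x)\ge\alpha e\cdot y'+\delta|x'|$ with some $\delta>0$.
\item[(b)] The subspace $Y_1$ is defined by putting some $k'<k$ electrons at the nucleus. For each $e$ as in \textup{(a)} there are channels with core $k'$ whose momenta converge to $(\xi,\alpha e)$.
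\end{enumerate}
\end{lem}

\begin{proof}
Let $\eta$ be a subgradient of $\mu_0$ at $x\neq0$, and let $\eta_{\rm t}$ be its projection to the collision subspace of $x$. By minimizing against a strictly touching quadratic function, we see that $\eta$ is a limit of subgradients of $\mu$ at points $t_nx_n$ with $t_n\downarrow0$, $x_n\to x$ and $\mu(t_nx_n)\to0$. Hence (M1) and Lemma \ref{lem:sandwich} give
\[
|\eta_{\rm t}|^2\le t-\tau\le|\eta|^2\quad\text{for some }t\in\CT.
\]
By homogeneity, $\eta_{\rm t}\cdot x=\mu_0(x)\ge\alpha|x|$. Choose $\delta$ so that $\CT$ does not meet $(\tau+\alpha^2,\tau+(\alpha+3\delta)^2]$. Then
\begin{equation}\label{eq:gap}
|\eta|\le\alpha+3\delta\quad\Longrightarrow\quad x/|x|\in\mathcal E,\quad \eta_{\rm t}=\alpha x/|x| .
\end{equation}

(a) Let $|\eta-\alpha e_0|\le\delta$, and suppose that the minimum of $\mu_0(x)-\eta\cdot x+|x|^2/2$ is negative. At a minimizer, $|x|<2\delta$ and $x/|x|$ is close to $e_0$ if $\delta$ is small. Moreover, $\eta-x$ is a subgradient there. By \eqref{eq:gap} and the choice of $e_0$, we have $x\in Y_1$, and the projection of $\eta$ to $Y_1$ equals $(\alpha+|x|)x/|x|$.

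For $\eta=(\alpha+\delta/2)e$, with $e\in Y_1$ near $e_0$, the minimum is indeed negative. Hence $e\in\mathcal E$. For $\eta=\alpha e_0+\eta'$ with $\eta'\perp Y_1$, it cannot be negative. This gives the lower bound for $e_0$, and the same argument applies to each $e$.

(b) Take $t_n\downarrow0$ and $x_n\to e$ with $\mu(t_nx_n)/t_n\to\alpha$. Fix $0<\beta_1<\min(\beta,\delta)$, with $\beta$ from \eqref{eq:tang} and $\beta_1$ so small that $\tau+\alpha^2+\beta_1^2\notin\CT$. Minimize over all of $X$ the function
\[
\mu(t_nx)/t_n-\alpha e\cdot y'-\beta_1|x'|+|y'-e|^2 .
\]
Since $\mu(x)\ge\beta|x|$, the minimizers are bounded. By (a) they converge to $e$.

Suppose that $x'\ne0$ at infinitely many minimizers. Then (M1) produces subgradients of $S$ that lie in the collision subspaces of their base points. Their squared lengths tend to $|\xi|^2+\alpha^2+\beta_1^2$. This contradicts Lemma \ref{lem:sandwich}. So $x'=0$ for large $n$.

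The minimizing property now gives \eqref{eq:tang} in the variables $((y,y'),x')$, for all $x'$, after subtracting a quadratic term from the test function. The momenta of these tangencies converge to $(\xi,\alpha e)$. By Lemma \ref{lem:eigen} the new internal Hamiltonian has an eigenvalue, so it contains no cluster without the nucleus.
\end{proof}

\section{Exclusion of the maximal decay rate}\label{sect:max}

The procedure of Lemma \ref{lem:emit} would end prematurely if all remaining electrons left at once. The next proposition rules this out. Step 3 of its proof is modelled on unique continuation for the heat equation \cite{Poon,Esc}.

\begin{prop}\label{prop:max}
If $N\ge2$, then $\min_{|z|=1}S(z)<\sqrt{-E}$.
\end{prop}

\begin{proof}
Let $\kappa=\sqrt{-E}$, and suppose that $\alpha=\kappa$ for the channel at the origin. By Lemma \ref{lem:emit}(a), $e_0$ is a tangency of energy $0$. By Lemma \ref{lem:eigen} and Proposition \ref{prop:facts}(b), $e_0$ is not a collision point. The collision-free part of the sphere is connected, and $\mathcal E$ is closed. It is also open in that part, by Lemma \ref{lem:emit}(a). Hence $S(z)=\kappa|z|$ everywhere.

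Take a unit vector $z^0$ with exactly one electron at the nucleus and no other collisions. Then $X=\R^3$ and $V^X=-Z/|x|$. Put
\[
t=(|z|+z\cdot z^0)/2,\qquad t_*=(|y|+y\cdot y^0)/2 .
\]
Let $u$ be $\psi$ multiplied by a smooth cut-off to a narrow cone around $z^0$ and to $t\ge T$, where $T$ is large. On the lateral boundary of the cone, $|z|/t$ exceeds a constant greater than $1$. Therefore
\[
e^{\beta t}u\in L^2\ \ (\beta<\kappa),\qquad e^{(\kappa+c)t}(\CH-E)u\in L^2\ \text{ for some }c>0.
\]
We shall show that $e^{(\kappa+\eps)t}u\in L^2$ for some $\eps>0$. This contradicts $S(z^0)=\kappa$.

\emph{Step 1.} The function $t_*\le t$ is convex and depends only on $y$. Apply \eqref{eq:carl} with $F=\beta t_*-M\log t_*$. We have $\nabla F\cdot\nabla V=O(t^{-2})$ and $F''\ge Mt_*^{-2}\nabla t_*\otimes\nabla t_*$. For large $M$, letting $\beta\uparrow\kappa$, we get $t^{-M-1}e^{\kappa t_*}u\in L^2$.

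\emph{Step 2.} Let $v=e^Fu$ with $F=\beta t-t^{3/8}$. Uniformly as $\beta\uparrow\kappa$,
\[
\|\nabla v\|^2+\int(V+\kappa^2-|\nabla F|^2)|v|^2=O(1).
\]
In the cone we have $V\ge-C/|x|$ and $\kappa^2-|\nabla F|^2\ge\kappa^2(1-t/|z|)\ge\kappa^2|x|^2/4|z|^2$. So the potential in the integral is at least $ct^{-2/3}$ outside a region $|x|\le C_1t^{2/3}$. Inside that region $t-t_*\lesssim t^{1/3}$, so the $L^2$-norm of $v$ there is bounded by Step 1. Hardy's inequality now gives
\begin{equation}\label{eq:apriori}
t^{-1/3}e^{\kappa t-t^{3/8}}u\in L^2 .
\end{equation}

\emph{Step 3.} Let $z_\perp$ be the component of $z$ orthogonal to $z^0$, and use the parabolic coordinates $t$ and $w=z_\perp/\sqrt t$. Then $|z|=t+|w|^2/4$ and
\[
|z|\Delta=t\p_t^2+\tfrac{d-1}2\p_t+\Delta_w+\tfrac1{4t}\Delta_{\mathbb S},
\]
where $\Delta_{\mathbb S}$ is the angular Laplacian in $w$. The function $g=t^{(d-1)/4}u$, with values in $L^2(dw)$, satisfies
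\[
-tg''+\kappa^2tg+A(t)g=\rho,\qquad e^{(\kappa+c')t}\rho\in L^2,
\]
for some $c'>0$. Here
\[
A=-\Delta_w+\frac{\kappa^2|w|^2}4+\frac{c_d-\Delta_{\mathbb S}}{4t}-\mathsf U+|z|V^Y,\qquad
\mathsf U=\frac{Z|z|}{|x|}\ge\frac{Z\sqrt t}{|w|},
\]
and $c_d=(d-1)(d-5)/4\ge0$. In a narrow cone $t\p_t\mathsf U\ge0.45\,\mathsf U$, and both $|z|V^Y$ and $t\p_t(|z|V^Y)$ are bounded. Hence, as forms on functions supported in the cone,
\begin{equation}\label{eq:mono}
tA'\le C_0,\qquad tA'-\tfrac25A\le C-0.05\,\mathsf U-\kappa^2|w|^2/10\le-c_0t^{1/3}.
\end{equation}

Let $v=e^Fg$, where $F(0)=0$ and
\[
F'=\kappa+\nu(t)/t,\qquad \nu=\nu_1-\delta t^{2/5},\qquad \nu_1=\eps t(1+t/t_1)^{-3/4}.
\]
Here $\eps<c'$ is small and fixed, $t_1\ge T$, and $\delta>0$ is small. The equation becomes
\[
-tv''+2tF'v'+(A-q)v=e^F\rho,\qquad q=2\kappa\nu+(\nu^2+\nu)/t-\nu' .
\]
For $\delta=0$ the bound $t\nu_1'\ge\nu_1/4$ gives $tq'\ge C_0+2$ on $[T,\infty)$, provided that $T$ is large. This choice of $T$ does not depend on $t_1$. For fixed $t_1$, uniformly in $\delta\le1$, we also have $tq'-\frac25q=O(t^{1/4})$. In view of \eqref{eq:mono} we can choose $t_2\ge t_1$, and then any sufficiently small $\delta$, so that
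\[
-\big(\omega(A-q)\big)'\ge\omega/t,\qquad\text{where }\omega=\min\{1,(t_2/t)^{2/5}\}.
\]
Pair the equation with $2\omega v'$ and integrate. This is legitimate by \eqref{eq:apriori}, since $2/5>3/8$. As $(t\omega)'\ge0$ and $F'\ge\kappa/2$, we get
\[
\int\frac\omega t\|v\|^2\,dt\lesssim\int\frac\omega t\|e^F\rho\|^2\,dt\lesssim1,
\]
uniformly in $t_1,t_2,\delta$. Let $\delta\to0$ and then $t_1\to\infty$. This gives $t^{-1/2}e^{(\kappa+\eps)t}g\in L^2$, and the required bound for $u$ follows with a smaller $\eps$.
\end{proof}

From now on $N\ge4$, $Z>1$ and $n=N-1$. In a channel with core $1$ we label the outer electrons $1,\dots,n$ and put $y_0=\xi_0=0$. For a pair $a=\{i,j\}\subset\{0,\dots,n\}$, $i>j$, write $y_a=y_i-y_j$, and likewise for other vectors. Let $c_a=1-Z$ if $0\in a$, and $c_a=1$ otherwise.

\begin{thm}\label{thm:channel}
There is a channel with core $1$ whose momentum $\xi=(\xi_1,\dots,\xi_n)$ has the following properties.
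\begin{enumerate}
\item[(N1)] Any three of the vectors $\xi_1,\dots,\xi_n$ are linearly independent.
\item[(N2)] For each choice of signs in $\eta(\xi)=\sum_a\pm c_a/|\xi_a|$, the numbers $\theta_a=\xi_a\cdot(\nabla\eta)_a/|\xi_a|^2$ are pairwise distinct.
\end{enumerate}
\end{thm}

\begin{proof}
Start from the origin and apply Lemma \ref{lem:emit} repeatedly. If the core is $k\ge2$, then Proposition \ref{prop:max}, applied to the eigenfunction in \eqref{eq:core}, gives $\tau+\alpha^2<0$. So the new channels may be taken with negative energy, and then $k'\ge1$ by Lemma \ref{lem:eigen}. The process ends with core $1$.

At each step $e$ ranges over an open subset of a sphere. We can therefore keep every set of at most three outer momenta linearly independent.

It remains to secure the open condition (N2) at the last step. Let $\xi_n$ vary over a sphere, with the other vectors fixed. The functions $1$ and $|\xi_i-\xi_n|^{-3}$, $1\le i<n$, have different complex branch loci. Hence they are linearly independent over the rational functions on the sphere. Up to a common sign, the coefficient of $|\xi_i-\xi_n|^{-3}$ in $\theta_a$ is $2$ for $a=\{i,n\}$. For $a=\{i,j\}$ and $a=\{j,n\}$, with $j\ne i,n$, it is respectively
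\[
\frac{(\xi_i-\xi_j)\cdot(\xi_i-\xi_n)}{|\xi_i-\xi_j|^2}\qquad\text{and}\qquad
\frac{(\xi_n-\xi_j)\cdot(\xi_n-\xi_i)}{|\xi_n-\xi_j|^2},
\]
and both are non-constant. For all other pairs it is $0$.

This distinguishes each pair $\{i,n\}$, $i\ge1$, from all others. Pairs not containing $n$ have different sets of non-zero coefficients. For $\{0,n\}$ all the coefficients are non-zero. They differ from those of $\{i,j\}$, $1\le i,j<n$, because $\xi_i$ is not parallel to $\xi_i-\xi_j$. So (N2) holds for generic $\xi_n$.
\end{proof}

\section{Reduction to the outer electrons}\label{sect:red}

Suppose that $f$ satisfies \eqref{eq:kernel}, and fix a channel as in Theorem \ref{thm:channel}. Put $h=1/R$ and rescale $y\mapsto y/h$, leaving $x\in\R^3$ unchanged. Let $p^0=(y^0,\xi^0)$, where $\xi^0=-\nabla\varphi(y^0)$. Clearly $\xi^0$ satisfies (N1) and (N2).

From now on $\xi$ is the symbol of $h\nabla_y$. Formal series of symbols are composed by the rule
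\[
a\#b=\sum_\alpha\frac{h^{|\alpha|}}{\alpha!}\,\p_\xi^\alpha a\,\p_y^\alpha b .
\]
The operator $\CH-E$ becomes $\mathcal L=\CH_1-\tau+P_0+W$, where $P_0=\tau-E-\xi^2$ and
\[
W=h\sum_{1\le i<j}\frac1{|y_i-y_j|}+h\sum_j\Big(\frac1{|y_j-hx|}-\frac Z{|y_j|}\Big)\sim\sum_{l\ge0}h^{l+1}W_l .
\]
Here $W_0=\sum_ac_a/|y_a|$, $W_1=\sum_j|y_j|^{-3}\,y_j\cdot x$, and each $W_l$ is a polynomial in $x$.

Let $\SP$ be the projection onto $\ker(\CH_1-\tau)\cong\C^r$. The reduced resolvent of $\CH_1$ at $\tau<0$ preserves the class of functions all of whose polynomial multiples lie in $L^2$. So we can solve recursively
\[
(\CH_1-\tau)\Pi=\Pi\#(\SP W\Pi)-W\Pi-(P_0\#\Pi-\Pi\#P_0),\qquad\SP\Pi=1 .
\]
This gives a formal series $\Pi$ with values in the maps from $\C^r$ to that class, and
\[
\mathcal L\#\Pi=\Pi\#P,\qquad P=P_0+\SP W\Pi=P_0+hW_0+h^2P_2+\dots,\qquad P_2=\SP W_1\SP .
\]
Define the row vector $B=\int f(x)\Pi\,dx$. The coefficients of $\Pi$, $P$ and $B$ are polynomials in $\xi$, $y$ and the $|y_a|^{-1}$. Thus they are holomorphic on the finite covering $\widetilde\Omega$ of
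\[
\Omega=\{(y,\xi)\in\C^{3n}\times\C^{3n}:\ y_a^2\ne0\text{ for all }a\}
\]
on which all $|y_a|=\sqrt{y_a^2}$ are single-valued.

The sheaf $\mathcal W=(\CO[[h]],\#)$ on $\widetilde\Omega$ is Noetherian \cite[\S\S1.2, 2.2]{KS}. In particular it is coherent, and increasing sequences of coherent submodules of $\mathcal W^r$ are locally stationary. Let $\CN\subset\mathcal W^r$ consist of the rows $K$ such that $h^lK$ belongs, for some $l$, to the left module generated by $B$ and the rows of $P$. Then $\CN$ is coherent. So is the sheaf $\CN_0\subset\CO^r$ of its leading coefficients. Hence
\[
\Sigma=\operatorname{supp}(\CO^r/\CN_0)
\]
is a closed analytic set, and so is its projection $\overline\Sigma\subset\Omega$.

\begin{lem}\label{lem:supp}
We have $p^0\in\Sigma$.
\end{lem}

\begin{proof}
Let $v=v_R$, and write $\approx$ for equality modulo $O(h^\infty)\|v\|$. By Lemma \ref{lem:real}, $v$ is microlocalized, in the variable $y$, at the single point $(y^0,0)$ of the real phase space.

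Conjugation by $e^{\varphi/h}$ turns a differential symbol $a$ into a symbol $a(y,ip-\nabla\varphi)+O(h)$. Each of its coefficients is a differential expression in $a$. The same formulas define a homomorphism from the stalk $\mathcal W_{p^0}$ to formal smooth symbols near $(y^0,0)$. By the semiclassical calculus \cite{Zw}, $\mathcal W_{p^0}$ thus acts on microlocalized families modulo $\approx$. All operators below act in this way. We cut $W$ off outside a neighbourhood of the support of $v$, so that its norm is $O(h)$.

We have $\mathcal Lv\approx0$. Let $\chi=\SP v$ and $w=v-\Pi\chi$. Then $\SP w\approx0$ and $\mathcal Lw\approx-\Pi P\chi$. Applying $\SP$ gives $P\chi\approx-\SP Ww$, and hence
\[
(\CH_1-\tau)w\approx-P_0w-Ww+\Pi\SP Ww .
\]
Since $P_0(p^0)=0$, the right-hand side is $o(\|w\|)+O(h^\infty)\|v\|$. Therefore $w\approx0$, $P\chi\approx0$ and $\|\chi\|\sim\|v\|$.

In a channel \eqref{eq:tang} holds for all $x$. Together with \eqref{eq:eigen}, this shows that the cut-off in $x$ in the definition of $v$ has a negligible effect. So \eqref{eq:kernel} gives $\int fv\,dx\approx0$, that is, $B\chi\approx0$.

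Thus $K\chi\approx0$ for every $K\in\CN_{p^0}$. If $p^0\notin\Sigma$, then $\CN_{p^0}$ contains the rows of a matrix $1+O(h)$. This gives $\chi\approx0$, a contradiction.
\end{proof}

\section{The characteristic variety}\label{sect:char}

We say that $\CN_0$ is \emph{stable} under a holomorphic vector field $\mathsf X$ near a point if, for some holomorphic matrix $C$,
\[
\mathsf XK+KC\in\CN_0\quad\text{for all }K\in\CN_0.
\]
Solving a linear differential equation for a set of generators, we find generators that are constant along $\mathsf X$ after a change of frame. No change of frame is needed if $C=0$. It follows that $\Sigma$ is invariant under $\mathsf X$. It also follows that $\CO^r/\CN_0$ has no non-zero sections supported in a hypersurface transversal to $\mathsf X$.

Put $D=2\xi\cdot\nabla_y$ and $\{a,b\}=\nabla_\xi a\cdot\nabla_yb-\nabla_ya\cdot\nabla_\xi b$. The \emph{line} through $p=(y,\xi)$ consists of the points $p_t=(y+2t\xi,\xi)$, $t\in\C$. A \emph{zero of the pair $a$} is a root of $(y_a+2t\xi_a)^2$. It is \emph{unshared} if it is not a zero of another pair.

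\subsection{Periods}
Let $K=K_0+hK_1+\dots\in\CN$. Then $\CN$ also contains $h^{-1}(K\#P-(P_0+hW_0)\#K)$, which equals
\[
DK_0+h\big(DK_1+\Delta_yK_0+\{K_0,W_0\}+K_0P_2\big)+O(h^2).
\]
So $\CN_0$ is stable under $D$ with $C=0$. It has generators $K_0$ with $DK_0=0$, and they remain generators under continuation along lines.

For such a generator the coefficient of $h$ above belongs to $\CN_0$. Moreover, $K_1$ is determined by $K_0$ modulo $\CN_0$, because $hK\in\CN$ implies $K\in\CN$. Integrate along a path in the $t$-plane that starts and ends at the same value of $t$. The flow $p\mapsto p_t$ preserves both $K_0$ and the bracket, so we obtain
\begin{equation}\label{eq:period}
\{K_0,\Phi\}+K_0\int P_2(p_t)\,dt+K_1^+-K_1^-\in\CN_0,\qquad \Phi(p)=\int W_0(p_t)\,dt .
\end{equation}
Here $K_1^\pm$ are the values of $K_1$ at the two ends of the path. If the path is closed on $\widetilde\Omega$, these terms drop out, and $\CN_0$ is stable under the Hamilton field of $\Phi$.

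\begin{lem}\label{lem:flows}
Suppose that $\xi_b^2\ne0$ for all pairs $b$. Then near any point of $\widetilde\Omega$ over $(y,\xi)$, the sheaf $\CN_0$ is stable under the Hamilton fields of
\begin{enumerate}
\item[(a)] $\sum_bc_b/|\xi_b|$, for some determination of the square roots;
\item[(b)] $\xi_a^2$, for every pair $a$ that has an unshared zero.
\end{enumerate}
\end{lem}

\begin{proof}
A large circle gives $\Phi=\pi i\sum_bc_b/|\xi_b|$, which proves (a). If $a$ has a simple unshared zero, we may go round it before passing to the circle. This changes the sign of the term $b=a$ only, and we subtract the two results. If the zero is double, a small circle around it gives $\Phi=\pm\pi ic_a/|\xi_a|$. In both cases $c_a\neq0$.
\end{proof}

Call a line \emph{regular} if $\xi_b^2\neq0$ for all $b$ and each of the six pairs in $\{0,1,2,3\}$ has an unshared zero. This is an open condition. Near a regular line, $\Sigma$ is invariant under the translations
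\begin{equation}\label{eq:transl}
y_j\mapsto y_j+\sum_{i=1}^3M_{ji}\xi_i,\quad j=1,2,3,\qquad M=M^T .
\end{equation}

These translations do not change $\xi$. To move $\xi$ we use the angular momenta $J_j=y_j\times\xi_j$. The two zeros of $\{0,j\}$ coincide exactly when $J_j^2=0$.

\begin{lem}\label{lem:wake}
Consider a regular line on which $\xi_1,\xi_2,\xi_3$ are linearly independent and $J_j\ne0$ is null for some $j\le3$. Near this line, $\Sigma\cap\{J_j^2=0\}$ is invariant under the Hamilton flow of $J_j^2$.
\end{lem}

\begin{proof}
The vectors $\xi_j\times\xi_i$, $i\le3$, span the plane $\xi_j^\perp$. So one of the translations \eqref{eq:transl} is transversal to $\{J_j^2=0\}$. Hence, on every sheet, $\CO^r/\CN_0$ has no sections supported in this hypersurface.

On a nearby line with $J_j^2\ne0$ the double zero splits into two. Apply \eqref{eq:period} to a short path with fixed end points that encircles just one of them. By the preceding paragraph, $K_0\in\CN_0$ on the final sheet also where $J_j^2=0$. So the terms $K_1^\pm$ can be chosen holomorphic across $J_j^2=0$.

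Only the pair $a=\{0,j\}$ contributes to the integrals. The functions $|y_j|^{-1}$ and $y_j|y_j|^{-3}$ have the primitives
\[
\frac{\log(|\xi_j||y_j|+y_j\cdot\xi_j)}{2|\xi_j|}\qquad\text{and}\qquad \frac{y_j\times J_j}{2J_j^2\,|y_j|}.
\]
Thus $\Phi=\pm c_a(2|\xi_j|)^{-1}\log J_j^2$ up to a holomorphic term, and $\int P_2\,dt$ has at most a simple pole on $J_j^2=0$.

Continuing \eqref{eq:period} around this hypersurface shows that the coefficient of $\log J_j^2$ belongs to $\CN_0$. We discard it and multiply by $J_j^2$. This gives
\[
\{K_0,J_j^2\}+K_0C\in\CN_0+J_j^2\CO^r
\]
with a holomorphic $C$, first off the hypersurface and then, by the first paragraph, on it. So $\CN_0+J_j^2\CO^r$ is stable under the Hamilton field of $J_j^2$.
\end{proof}

\subsection{Moving three electrons}
Let $\kappa_j=|\xi_j^0|>0$.

\begin{lem}\label{lem:big}
There are a vector $J$ and fixed values of $(y_m,\xi_m)$, $m>3$, with $\xi_m=\xi_m^0$, for which the following holds. The set $\overline\Sigma$ contains every point of $\Omega$ with these values such that $\xi_1,\xi_2,\xi_3$ are linearly independent and
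\[
\xi_j^2=\kappa_j^2\quad(j=1,2,3),\qquad J_1+J_2+J_3=J .
\]
\end{lem}

\begin{proof}
We repeatedly use the identity theorem: if $\overline\Sigma$ contains an open piece of a connected complex submanifold of $\Omega$, then it contains all of it.

By Lemmata \ref{lem:supp} and \ref{lem:flows}(a), $\overline\Sigma$ contains the points $(y^0+\sigma\nabla\eta(\xi^0),\xi^0)\in\Omega$, with $\eta$ as in (N2). For large real $\sigma$ both zeros of the pair $a$ have real part $-\sigma\theta_a/2+O(1)$. So by (N2) the line is regular. We take $J$ and $y_m$ from such a point.

For fixed independent $\xi_1,\xi_2,\xi_3$, the translations \eqref{eq:transl} act transitively on the six-dimensional affine space $\{J_1+J_2+J_3=J\}$. Call it the \emph{fibre} over $\xi$. If $\overline\Sigma$ contains one regular point of a fibre, then it contains the intersection of that fibre with $\Omega$. In a fibre, any one of $y_1,y_2,y_3$ can be prescribed arbitrarily.

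Let $\xi$ be close to $\xi^0$, with its fibre in $\overline\Sigma$. Let $\sn\ne0$ be a null vector orthogonal to $\xi_j$, $j\le3$, and choose a point of the fibre with $J_j=\sn$. The shifts $y_i\mapsto y_i+2\sigma s_i\xi_i$, $i\le3$, preserve all $J_i$. Put $s_i=0$ for $i>3$. As $\sigma\to\infty$, the zeros divided by $\sigma$ tend to
\[
-s_i\ \text{ for the pair }\{0,i\},\qquad -\frac{s_i-\omega s_k}{1-\omega}\ \text{ for the pair }\{i,k\}.
\]
Here $\omega$ is a root of $(\omega\xi_i-\xi_k)^2=0$, and it is non-real by (N1). For generic $s$ the limits belonging to each pair in $\{0,1,2,3\}$ differ from those of all other pairs. So we can make the line regular.

Now apply Lemma \ref{lem:wake}. The flow of $J_j^2$ rotates $(y_j,\xi_j)$ about the axis $J_j$. It preserves $J$ and moves $\xi_j$ with velocity proportional to $\sn\times\xi_j=\pm i\kappa_j\sn$. The line stays regular for a short time. Hence $\overline\Sigma$ contains the fibres over the ruling $\xi_j+\C\sn$ of the complex sphere $\xi_j^2=\kappa_j^2$.

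Using both rulings for each $j$, we reach the fibres over all $\xi$ near $\xi^0$ in the product of the three spheres. The set in the statement is connected, and the lemma follows.
\end{proof}

Fix linearly independent null vectors $\sn_1,\sn_2,\sn_3\in\C^3$. Note that $\sn_i\cdot\sn_j\ne0$ for $i\neq j$.

\begin{lem}\label{lem:null}
For all $s\in(\C\setminus\{0\})^3$ outside a proper algebraic subset there is a point $p^*=(y,\xi)$ with the following properties.
\begin{enumerate}
\item[(a)] The line through $p^*$ lies in $\overline\Sigma$, apart from the zeros, and $\xi_b^2\ne0$ for all $b$.
\item[(b)] For $j\le3$ we have $y_j\cdot\xi_j\neq0$ and $y_j/(2y_j\cdot\xi_j)=s_j\sn_j$.
\item[(c)] The value $t=0$ is a zero of $\{0,1\},\{0,2\},\{0,3\}$ and of no other pair. The second zero of each of these three pairs is unshared.
\end{enumerate}
\end{lem}

\begin{proof}
Take generic numbers $\ell_j\neq0$, and null vectors $\sn_j'$ with $\sn_j\cdot\sn_j'=1$. Changing $\sn_j'$ adds an arbitrary multiple of $\sn_j$ to $\sn_j\times\sn_j'$. So we can arrange that $\sum_j\ell_j\,\sn_j\times\sn_j'=J$. Put
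\[
y_j=2\ell_js_j\sn_j,\qquad \xi_j=\frac{\sn_j'}{2s_j}+\kappa_j^2s_j\sn_j,\qquad j=1,2,3 .
\]
Then $\xi_j^2=\kappa_j^2$, $y_j\cdot\xi_j=\ell_j$ and $\sum J_j=J$. The $\xi_j$ are independent for generic $s$.

For $m>3$ we take the values from Lemma \ref{lem:big} and move all $y_m$ along their lines by a large common time. This is allowed, since $\overline\Sigma$ is invariant under $D$ and the set in Lemma \ref{lem:big} is invariant under \eqref{eq:transl}.

Write $y_j(t)=y_j+2t\xi_j$. For $j\le3$ we have $y_j(t)^2=4t(\ell_j+\kappa_j^2t)$, so the second zeros $t_j=-\ell_j/\kappa_j^2$ are distinct. At $t=0$ we have $(y_i-y_j)^2=-2y_i\cdot y_j\ne0$ for $1\le i<j\le3$.

In the remaining cases where a pair $\{i,j\}$, $i,j\ge1$, involves one of the first three electrons, $(y_i(t)-y_j(t))^2$ is a Laurent polynomial in $s$ with constant term $y_i(t)^2+y_j(t)^2$. At the relevant values $t\in\{0,t_1,t_2,t_3\}$ this term is non-zero, by the choice of the $\ell_j$ and $y_m$. Pairs in $\{0,4,\dots,n\}$ have no zeros at these values, by the choice of the $y_m$. Similarly, the constant term of $(\xi_i-\xi_j)^2$ is $\kappa_i^2+\kappa_j^2>0$.
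\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sect:proof}

Fix $s$ and $p^*$ as in Lemma \ref{lem:null}, and put $\nu_j=s_j\sn_j$. For $I\subset\{1,2,3\}$ define maps $T_I(\lambda)$ from $\ker(\CH_1-\tau)$ to $L^2(\R^3)$. The map $T_\varnothing$ is the inclusion, and
\begin{equation}\label{eq:T}
T_I(\lambda)=\Big(\CH_1-\tau+\sum_{j\in I}\lambda_j\Big)^{-1}\sum_{j\in I}\big(e^{\lambda_j\nu_j\cdot x}-Z\big)T_{I\setminus\{j\}}(\lambda).
\end{equation}
Fix $0<b<\sqrt{-\tau}$. By the Combes--Thomas argument, the resolvent in \eqref{eq:T} is meromorphic for $\re\lambda_j>0$ on each of the spaces $e^{-b'|x|}L^2$, $0\le b'\le b$. Hence $T_I$ is meromorphic on the convex domain
\begin{equation}\label{eq:dom}
\re\lambda_j>0,\qquad|\lambda_js_j|<\mu_*,\qquad j=1,2,3,
\end{equation}
with some $\mu_*>0$ independent of $s$.

\begin{prop}\label{prop:born}
There is a unit vector $\phi\in\ker(\CH_1-\tau)$ such that $\int f\,T_{\{1,2,3\}}(\lambda)\phi\,dx=0$ on \eqref{eq:dom}.
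\end{prop}

The proof occupies the next three subsections. For $j\le3$ put $D_j=2\xi_j\cdot\nabla_{y_j}$ and $q_j=y_j^2$. Near $p^*$ we complete $q=(q_1,q_2,q_3)$ to coordinates $(q,w)$ with $D_jw=0$ and $w(p^*)=0$. Then $D_j=4(y_j\cdot\xi_j)\p_{q_j}$.

Let $t_j$ be the small root of $(y_j-2t_j\xi_j)^2=0$. Then $(t,w)$ are also coordinates, and in them $D_j=\p_{t_j}$. Since $(\nabla_yt_j)^2=0$, the operator $\Delta_y$ contains no second derivatives in $t$. We work on cones
\[
\mathcal C=\{|t_j/\delta-1|<c\ \text{ for }j=1,2,3\text{ and some }0<\delta\le\delta_0;\ w\text{ small}\},
\]
on a sheet over which the line lies in $\Sigma$.

\subsection{Removing the interaction}
By integrating along lines, solve $P\#G=G\#P_0$ on $\mathcal C$, with $G=1$ on the transversal $t_1=\delta_0$. The leading coefficient $G_0=\exp\int W_0\,dt$ is scalar. As $W_0=O(\delta^{-1/2})$, it has a non-zero limit as $\delta\to0$.

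The module $\CN'=\CN\#G$ has the same leading coefficients as $\CN$, and it contains the rows of $P_0\cdot1$. So it is preserved by the derivation
\[
K\mapsto h^{-1}(K\#P_0-P_0\#K)=(D+h\Delta_y)K.
\]
As before, it has local generators annihilated by this derivation. Their coefficients are polynomials along lines. Thus the flow of the derivation, which consists of automorphisms of $\mathcal W$, extends $\CN'$ to a coherent module in a full neighbourhood of $p^*$. The extension still has the property that $hK\in\CN'$ implies $K\in\CN'$. Its sheaf $\CN_0'$ of leading coefficients is proper at $p^*$. By Lemmata \ref{lem:flows}(b) and \ref{lem:null}(c), it is stable under $D_1,D_2,D_3$.

\subsection{A formal solution on the slice $w=0$}
Let $\CO_q$ be the ring of germs of holomorphic functions of $q$, and let $(w)$ be the ideal generated by the coordinates $w$.

\begin{lem}\label{lem:functional}
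There are operators
\[
\CD_lK=\sum_{|\alpha|\le M_l}\p_w^\alpha K(q,0)\,c_{l\alpha}(q),\qquad l=0,1,\dots,
\]
with holomorphic column vectors $c_{l\alpha}$, $M_0=0$ and $c_{00}(0)\ne0$, such that $\CD=\sum h^l\CD_l$ annihilates $\CN'$ at $p^*$.
\end{lem}

\begin{proof}
For each $M$, the quotient $\CO^r/(\CN_0'+(w)^M\CO^r)$ is a finitely generated $\CO_q$-module with a connection. Hence it is free. For $M=1$ it is non-zero, and this gives $\CD_0$.

Suppose that $\CD_0,\dots,\CD_{l-1}$ annihilate $\CN'$ modulo $h^l$. For $K\in\CN'$ put $\Theta(K)=\sum_{i<l}\CD_iK_{l-i}$. If $K_0=0$, then $K/h\in\CN'$ and so $\Theta(K)=0$. Thus $\Theta$ depends only on $K_0\in\CN'_0$. It is $\CO_q$-linear, because $a\#K=aK$ when $a$ is a function of $y$.

For large $M$ it vanishes on $(w)^M\CN_0'$, as one sees by considering $a\#K$ with $a\in(w)^M$. By the Artin--Rees lemma it vanishes on $\CN_0'\cap(w)^{M'}\CO^r$ for some $M'$. By freeness of the quotient, $-\Theta$ extends to an $\CO_q$-linear map $\CD_l:(\CO/(w)^{M'})^r\to\CO_q$.
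\end{proof}

For a generator $K$ of $\CN'$, each coefficient of $\CD(a\#K)$ is a differential expression in $a$ with holomorphic coefficients. It vanishes for all germs $a$ at $p^*$, and hence identically. So to any given order in $h$, $\CD$ annihilates $\CN'$ at all points of the slice near $p^*$. In particular, with $U=\Pi\#G$,
\begin{equation}\label{eq:DU}
\CD\Big(\int fU\,dx\Big)=\CD(B\#G)=0\quad\text{on }\mathcal C\cap\{w=0\}.
\end{equation}

\subsection{The leading singularity}
The identity $\mathcal L\#U=U\#P_0$ reads
\[
(\CH_1-\tau+W-hD-h^2\Delta_y)U=0.
\]
We say that a formal series has \emph{order} $\mu$ if its coefficient of $h^l$ is $O(\delta^{\mu-l})$, on a cone that may shrink with $l$. For functions of $x$ the bound is meant in all polynomially weighted $L^2$-norms.

By Cauchy's estimates the operators $hD$, $hD_j$ and $\p_w$ preserve the order, while $h^2\Delta_y$ raises it by $1$. The series $W$ and $hD_jW$ have order $1/2$. For $i\ne j$ the series $h^2D_iD_jW$ has order $3$.

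Put $U_I=\prod_{j\in I}(hD_j)\,U$. The $D_j$ commute with $D$ and $\Delta_y$, so
\begin{multline}\label{eq:UI}
(\CH_1-\tau-hD)U_I=-\sum_{j\in I}(hD_jW)U_{I\setminus\{j\}}\\
-(W-h^2\Delta_y)U_I-\sum_{\{i,j\}\subset I}(h^2D_iD_jW)U_{I\setminus\{i,j\}} .
\end{multline}
We claim that $U-G_0T_\varnothing$ has order $1/2$, and that $U_I$ has order $|I|/2$.

To prove this, argue by induction on $|I|$ and on the power $l$ of $h$. The component $(1-\SP)U_{I,l}$ is obtained from earlier coefficients by applying the reduced resolvent, and has the claimed size. The component $\SP U_{I,l}$ satisfies
\[
(D-W_0)\SP U_{I,l}=O(\delta^{\mu-l-1}),
\]
where $\mu$ is the claimed order, and it is bounded on the transversal. For $I=\varnothing$ we need only $l\ge1$. For $I\ne\varnothing$ only $l\ge|I|$ occurs. So $\mu<l$ in all cases. Since $W_0$ is integrable along lines, integration gives $O(\delta^{\mu-l})$, as claimed.

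Now substitute $t_j=\delta\mathsf t_j$ and $h=\delta\hbar$. By Montel's theorem, along a sequence $\delta\to0$ the series $\delta^{-|I|/2}U_I$ converge coefficientwise, weakly in the variable $x$. Denote their limits on $w=0$ by $\mathcal U_I$. The second line of \eqref{eq:UI} has higher order and disappears in the limit. We obtain
\[
\Big(\CH_1-\tau-\hbar\sum_{j=1}^3\p_{\mathsf t_j}\Big)\mathcal U_I=-\sum_{j\in I}\mathsf W_j\,\mathcal U_{I\setminus\{j\}},
\]
where $\mathcal U_\varnothing$ is a non-zero multiple of $T_\varnothing$ and, with non-zero constants $C_j$, $C_j'$,
\[
\mathsf W_j=C_j\hbar^2\,\p_{\mathsf t_j}\big[(\mathsf t_j-\hbar\nu_j\cdot x)^{-1/2}-Z\mathsf t_j^{-1/2}\big]
=C_j'\hbar^2\int_0^\infty\lambda^{1/2}e^{-\lambda\mathsf t_j}\big(e^{\hbar\lambda\nu_j\cdot x}-Z\big)\,d\lambda .
\]
For $I\ne\varnothing$ the coefficients of $\mathcal U_I$ tend to zero at infinity in the cone. This determines them uniquely. Consequently,
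\begin{equation}\label{eq:laplace}
\mathcal U_I=C_I\hbar^{2|I|}\int_{(0,\infty)^I}T_I(\hbar\lambda)\prod_{j\in I}\lambda_j^{1/2}e^{-\lambda_j\mathsf t_j}\,d\lambda_j,\qquad C_I\neq0 .
\end{equation}
Here $T_I(\hbar\lambda)$ stands for its Laurent series in $\hbar$. The resolvent has a simple pole at $\tau$. So each Laurent coefficient is bounded by a polynomial divided by $\prod_{j\in I}\lambda_j$, and the integrals converge.

Apply $\prod_{j=1}^3h\p_{q_j}$ to \eqref{eq:DU}. The terms in which a derivative falls on some $c_{l\alpha}$ have order at least $2$, and so do the terms with $l\ge1$. The remaining term has order $3/2$. In the limit we therefore get
\[
\int f\,\mathcal U_{\{1,2,3\}}\,c_{00}(0)\,dx=0.
\]
Let $\phi$ be the normalization of $c_{00}(0)$. By \eqref{eq:laplace} and the injectivity of the Laplace transform, all Laurent coefficients of $\int fT_{\{1,2,3\}}(\hbar\lambda)\phi\,dx$ vanish. Thus this function vanishes for small positive $\hbar\lambda$, and hence on all of \eqref{eq:dom}. Proposition \ref{prop:born} is proved.\qed

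\subsection{End of the proof}
By Lemma \ref{lem:null} we can take positive $s_j=\eps(1+o(1))$, $\eps\to0$. Let $\phi_\eps$ be the corresponding vectors from Proposition \ref{prop:born}. Along a subsequence they converge to a unit vector $\phi\in\ker(\CH_1-\tau)$.

Fix $\mu_j\in(0,\mu_*)$ and put $\lambda_j=\mu_j/s_j$, so that $\lambda_j\nu_j=\mu_j\sn_j$. As $\lambda\to+\infty$, the operators $\lambda(\CH_1-\tau+\lambda)^{-1}$ converge strongly to the identity on each of the spaces $e^{-b'|x|}L^2$. By \eqref{eq:T},
\[
\eps^{-3}T_{\{1,2,3\}}(\lambda)\phi_\eps\to\frac{1}{\mu_1\mu_2\mu_3}\prod_{j=1}^3\big(e^{\mu_j\sn_j\cdot x}-Z\big)\phi\quad\text{in }L^2(\R^3).
\]
Therefore
\[
\int f(x)\phi(x)\prod_{j=1}^3\big(e^{\mu_j\sn_j\cdot x}-Z\big)\,dx=0
\]
for all small $\mu_j>0$. Expand in powers of $\mu$. Since $Z\ne1$, the integral of $f\phi$ against each monomial $\prod_j(\sn_j\cdot x)^{\alpha_j}$ vanishes. These monomials span all polynomials, because the $\sn_j$ are linearly independent.

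The function $f\phi$ is exponentially integrable, so its Fourier transform is analytic, and all its derivatives vanish at the origin. Hence $f\phi=0$. The eigenfunction $\phi$ is real analytic on $\R^3\setminus\{0\}$ and not identically zero. So $f=0$, and Theorem \ref{thm:main} is proved.\qed

\begin{thebibliography}{99}
\bibitem{BC} E.~Balslev, J.M.~Combes, \emph{Spectral properties of many-body Schr\"odinger operators with dilatation-analytic interactions}, Comm. Math. Phys. 22 (1971), 280--294.
\bibitem{CP} J.~Cioslowski, K.~Pernal, \emph{Unoccupied natural orbitals in two-electron Coulombic systems}, Chem. Phys. Lett. 430 (2006), 188--190.
\bibitem{CT} J.M.~Combes, L.~Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. 34 (1973), 251--270.
\bibitem{Esc} L.~Escauriaza, \emph{Carleman inequalities and the heat operator}, Duke Math. J. 104 (2000), 113--127.
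\bibitem{FHOS} S.~Fournais, M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof, T.\O.~S\o rensen, \emph{Positivity and lower bounds to the decay of the atomic one-electron density}, arXiv:math-ph/0608022.
\bibitem{FS} S.~Fournais, A.V.~Sobolev, \emph{Eigenvalue asymptotics for the one-particle density matrix and one-particle kinetic energy density operator}, arXiv:2608.09570.
\bibitem{Fr} G.~Friesecke, \emph{On the infinitude of non-zero eigenvalues of the single-electron density matrix for atoms and molecules}, Proc. R. Soc. A 459 (2003), 47--52.
\bibitem{FH} R.~Froese, I.~Herbst, \emph{Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. 87 (1982), 429--447.
\bibitem{FHHH} R.~Froese, I.~Herbst, M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof, \emph{$L^2$-exponential lower bounds to solutions of the Schr\"odinger equation}, Comm. Math. Phys. 87 (1982), 265--286.
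\bibitem{GvL} K.J.H.~Giesbertz, R.~van Leeuwen, \emph{Natural occupation numbers: when do they vanish?}, J. Chem. Phys. 139 (2013), 104109.
\bibitem{Gil} T.L.~Gilbert, \emph{Hohenberg--Kohn theorem for nonlocal external potentials}, Phys. Rev. B 12 (1975), 2111--2120.
\bibitem{Goto} Y.~Goto, \emph{Exponential lower bounds for the spherically averaged density of atoms}, arXiv:2611.17969.
\bibitem{Hor} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem{HS} W.~Hunziker, I.M.~Sigal, \emph{The quantum $N$-body problem}, J. Math. Phys. 41 (2000), 3448--3510.
\bibitem{KS} M.~Kashiwara, P.~Schapira, \emph{Deformation quantization modules}, Ast\'erisque 345 (2012).
\bibitem{KD} J.~Katriel, E.R.~Davidson, \emph{Asymptotic behavior of atomic and molecular wave functions}, Proc. Natl. Acad. Sci. USA 77 (1980), 4403--4406.
\bibitem{Lev} B.Ya.~Levin, \emph{Distribution of Zeros of Entire Functions}, Amer. Math. Soc., 1980.
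\bibitem{Low} P.-O.~L\"owdin, \emph{Quantum theory of many-particle systems I}, Phys. Rev. 97 (1955), 1474--1489.
\bibitem{MPL} M.M.~Morrell, R.G.~Parr, M.~Levy, \emph{Calculation of ionization potentials from density matrices and natural functions, and the long-range behavior of natural orbitals and electron density}, J. Chem. Phys. 62 (1975), 549--554.
\bibitem{MZP} R.C.~Morrison, Z.~Zhou, R.G.~Parr, \emph{The problem of the rank of the exact first-order density matrix}, Theor. Chim. Acta 86 (1993), 3--11.
\bibitem{NS} G.~Nenciu, V.~Sordoni, \emph{Semiclassical limit for multistate Klein--Gordon systems: almost invariant subspaces, and scattering theory}, J. Math. Phys. 45 (2004), 3676--3696.
\bibitem{Per} P.A.~Perry, \emph{Exponential bounds and semi-finiteness of point spectrum for $N$-body Schr\"odinger operators}, Comm. Math. Phys. 92 (1984), 481--483.
\bibitem{Poon} C.-C.~Poon, \emph{Unique continuation for parabolic equations}, Comm. Partial Differential Equations 21 (1996), 521--539.
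\bibitem{RS} M.~Reed, B.~Simon, \emph{Methods of Modern Mathematical Physics IV}, Academic Press, 1978.
\bibitem{Sob} A.V.~Sobolev, \emph{Eigenvalue asymptotics for the one-particle density matrix}, Duke Math. J. 171 (2022), 3481--3513.
\bibitem{Ya} D.~Yafaev, \emph{Radiation conditions and scattering theory for $N$-particle Hamiltonians}, Comm. Math. Phys. 154 (1993), 523--554.
\bibitem{Zig} S.L.~Ziglin, \emph{Branching of solutions and nonexistence of first integrals in Hamiltonian mechanics I}, Funct. Anal. Appl. 16 (1982), 181--189.
\bibitem{Zw} M.~Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc., 2012.
\end{thebibliography}

\end{document}
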